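# Exponentially Accurate Born–Oppenheimer Approximation for Coulomb Molecules: Propagation, Lifetimes, Energy Levels, Scattering and Coherent States

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper contains five theorems on molecules with unregularized Coulomb interactions and nuclear masses of order $\epsilon^{-2}$. Each has an error bound $Ce^{-\gamma/\epsilon}$, of a kind previously available for analytic interactions. The first reduces the evolution of arbitrary states of bounded energy to that of an explicit nuclear Hamiltonian, for exponentially long times. The second shows that electronic excitations survive for such times. The third determines the rotational and vibrational levels. The fourth shows that excitation and charge transfer in atomic collisions are exponentially improbable, with no non-trapping assumption. These four results need a spectral gap only on a neighborhood of the classically allowed region. The fifth constructs coherent states, and needs a gap only along one classical orbit.

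## 1. Introduction

Our subject is the molecular Schrödinger equation
$$i\epsilon\,\partial_t\Psi=H\Psi,\qquad H=\epsilon^2T+h(X),\tag{1.1}$$
in the limit $\epsilon\to0$ of heavy nuclei. Here $\epsilon^2T$ is the nuclear kinetic energy, and $h(X)$ is the electronic Hamiltonian for point nuclei at positions $X$. The Born–Oppenheimer approximation [BO] confines the electrons to an isolated group of levels of $h(X)$. Transitions out of that group are expected to be exponentially small in $1/\epsilon$. For collisions this expectation is known as Massey's adiabatic criterion [Ma].

For Coulomb interactions, the known error bounds are powers of $\epsilon$. Expansions to all orders were obtained for coherent states in [H1], for eigenvalues in [KMSW], and for the evolution of general states in [MS2]. Wave operators are approximated in [KMW] under a non-trapping condition. The main tool for handling the singularities is Hunziker's distortion of the electronic coordinates [Hu], which has also been applied to diatomic resonances [MM].

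Exponential bounds are known when $h(X)$ depends analytically on $X$. Hagedorn and Joye proved them for coherent states [HJ3], and Martinez, Nenciu and Sordoni for general states [MS1, NS]. Quasimodes with one nuclear degree of freedom are treated in [HT], and scattering for matrix potentials in [BM, MNS]. The analyticity hypothesis excludes point nuclei, since derivatives of $|x-X|^{-1}$ become more singular at every order. To our knowledge, the corresponding statements for Coulomb molecules have remained open. Surveys of the subject include [HJ4, J, PST].

We prove these statements here. The results go beyond earlier work in four respects:

1. For Coulomb molecules, errors of arbitrary power order become exponentially small, and the approximation holds for exponentially long times (Theorems 3.1 and 3.2).
2. One explicit, energy independent operator gives all levels below a fixed energy with exponential accuracy (Theorem 3.3).
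3. Inelastic scattering amplitudes are exponentially small, even when the classical nuclear motion has trapped orbits (Theorem 3.4).
4. The finite time construction of [HJ3] has a counterpart for point nuclei (Theorem 3.5).

The method comes from the work of Hagedorn and Joye on scalar Schrödinger equations [HJ2]. They fix a formal expansion in advance and observe that each order adds a bounded number of oscillator quanta. This gives factorial bounds, and the series is stopped after $g/\hbar$ terms. The errors inside and outside the classically relevant region are then estimated separately.

We apply this scheme to Kato's perturbation series [K], with all of $\epsilon^2T$ as the perturbation. The order of a differential operator takes the place of the number of quanta. A cancellation makes that order grow by one at each step, although $T$ has order two. Hunziker's distortion restores analyticity only locally, but each term of Kato's series is independent of the distortion. The local truncations therefore fit together exactly.

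Almost invariant projections obtained by optimal truncation go back to adiabatic theory; see [N] and its references. We also use Ehrenpreis cutoffs [Hö], the nested domain proof of analytic elliptic regularity [MN], and a variant of Agmon's estimate.

## 2. Coulomb Molecules and Distorted Frames

There are $M\ge2$ nuclei with charges $Z_j>0$ and masses $m_j/\epsilon^2$, and $N\ge 1$ electrons of mass one. We remove the total center of mass and measure positions from the center of mass of the nuclei. Then $X$ ranges over $\{\sum m_jX_j=0\}$. We give this space the norm $|X|^2=\sum m_j|X_j|^2$ and identify it with $\mathbb R^d$, $d=3M-3$. In (1.1),
$$T=-\frac12\Delta_X-\frac1{2\sum m_j}\Big(\sum_i\nabla_{x_i}\Big)^2\ \ge0,$$
$$h(X)=-\frac12\Delta_x-\sum_{i,j}\frac{Z_j}{|x_i-X_j|}+\sum_{i<k}\frac1{|x_i-x_k|}+\sum_{j<k}\frac{Z_jZ_k}{|X_j-X_k|}.$$

The electronic space $\mathfrak h\subset L^2(\mathbb R^{3N})$ is the range of a non-zero orthogonal projection $\Sigma$ that is a real linear combination of permutations of the electrons. This accounts for spin and the Pauli principle. We write $\mathfrak h^s$ for its intersection with the Sobolev space of order $s$. The operator $H$ is self-adjoint in $L^2(\mathbb R^d;\mathfrak h)$ on the second Sobolev space, and is bounded below uniformly in $\epsilon$.

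Let $\lambda_1(X)\le\lambda_2(X)\le\cdots$ be the min-max values of $h(X)$, and put $\lambda_0=-\infty$. The values $\lambda_k$, $k\ge1$, are bounded below by the nuclear repulsion minus a constant.

Throughout, $\epsilon$ is sufficiently small. The letters $C,c,\gamma$ denote positive constants, independent of $\epsilon$, that may change from line to line.

**Lemma 2.1** ([Hu]). *Given $r_0>0$, there are $r_1$ and $C$ with the following property. If the internuclear distances at $X^0$ are at least $r_0$, there are unitary operators $U(X)$ on $\mathfrak h$, for $|X-X^0|<r_1$, such that*
$$UTU^{-1}=-\tfrac12\Delta_X+\sum_{a=1}^d t_a(X)\,\partial_a+t_0(X).$$
*The operators $UhU^{-1},\,t_0:\mathfrak h^2\to\mathfrak h$ and $t_a:\mathfrak h^1\to\mathfrak h$ extend holomorphically to the complex ball $|X-X^0|<r_1$, with norms at most $C$.*

**Proof:** Fix a real $f\in C_0^\infty(\{|x|<r_0/2\})$ with $f(0)=1$, and set
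$$\Gamma_X(x)=x+\sum_j(X_j-X_j^0)\,f(x-X_j^0).$$
For $X$ near $X^0$ this is a diffeomorphism of $\mathbb R^3$ that sends $X_j^0$ to $X_j$. Define
$$(U(X)v)(x)=\prod_i\big(\det D\Gamma_X(x_i)\big)^{1/2}\ v(\Gamma_X(x_1),\dots,\Gamma_X(x_N)).$$
By the chain rule, conjugation turns each derivative into a first order operator. Its coefficients are holomorphic in $X$ and smooth in $x$, with bounded derivatives.

Each Coulomb term becomes $|\Gamma_X(x)-\Gamma_X(x')|^{-1}$, where $x,x'$ are electron positions or points $X_j^0$. For complex $X$,
$$(\Gamma_X(x)-\Gamma_X(x'))^2=|x-x'|^2\,\big(1+O(|X-X^0|)\big).$$
So this term is holomorphic and bounded by $2|x-x'|^{-1}$. Hardy's inequality completes the proof. ∎

We call this representation the *frame* centered at $X^0$, and we keep the names $h$, $T$, $H$ in it. After decreasing $r_1$, Hardy's inequality also gives
$$\|v\|_{\mathfrak h^2}\le C(\|h(X)v\|+\|v\|).\tag{2.1}$$
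By the min-max principle, each $\lambda_k$ is therefore bounded and Lipschitz on these balls, uniformly in $X^0$.

## 3. The Main Results

Fix integers $1\le p\le q$ and energies $E<E_*$. Let
$$\mathcal U=\{X:\lambda_p(X)<E_*\},\qquad F_E=\mathbf 1_{(-\infty,E]}(H).$$
We assume $\mathcal U$ is not empty. It may be unbounded, but the internuclear distances are bounded below on it. The first four theorems use the following hypothesis.

**G:** *There is $\delta_0>0$ such that $\lambda_p-\lambda_{p-1}\ge\delta_0$ and $\lambda_{q+1}-\lambda_q\ge\delta_0$ on $\mathcal U$.*

The levels $\lambda_p,\dots,\lambda_q$ may cross one another, and nothing is assumed outside $\mathcal U$. Let $P(X)$ be the spectral projection for these levels, and let $\mathbf P$ be multiplication by $\mathbf 1_{\mathcal U}P$.

Restrict the quadratic form of $H$ to those elements of its form domain that lie in $\operatorname{Ran}\mathbf P$ and have compact support in $\mathcal U$. The closure defines the usual Born–Oppenheimer Hamiltonian $H_{\rm BO}$ on $\operatorname{Ran}\mathbf P$.

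Our first result is that a small correction makes $H_{\rm BO}$ exponentially accurate.

**Theorem 3.1.** *Assume G. There are a self-adjoint operator $H_{\rm eff}$ on $\operatorname{Ran}\mathbf P$, a uniformly bounded map $\mathbf W$ from $\operatorname{Ran}\mathbf P$ to $L^2(\mathbb R^d;\mathfrak h)$, and an orthogonal projection $\mathbf\Pi$, such that*
$$\|H_{\rm eff}-H_{\rm BO}\|\le C\epsilon^2,\qquad\|(\mathbf W^*-\mathbf P)F_E\|+\|(\mathbf\Pi-\mathbf P)F_E\|\le C\epsilon,$$
*and, for all real $t$,*
$$\big\|\big(e^{-itH/\epsilon}\,\mathbf\Pi-\mathbf W\,e^{-itH_{\rm eff}/\epsilon}\,\mathbf W^*\big)F_E\big\|\le C(1+|t|)\,e^{-\gamma/\epsilon}.$$

The three operators are given by (8.4). They are built from $T$, the resolvent of $h(X)$, a spatial cutoff, and one spectral projection of $H_{\rm BO}$.

The second result concerns the lifetime of the electronic state.

**Theorem 3.2.** *Assume G. Then*
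$$\|[e^{-itH/\epsilon},\mathbf\Pi]\,F_E\|\le C(1+|t|)\,e^{-\gamma/\epsilon}.$$
*In particular, $\|[e^{-itH/\epsilon},\mathbf P]F_E\|\le C\epsilon$ for $|t|\le e^{\gamma/(2\epsilon)}$.*

If $\mathcal U$ is bounded, a molecule prepared in these levels thus stays bound for an exponentially long time. This holds even if it has enough energy to dissociate along a lower level.

We next compare the min-max values $\mu_k$ of $H$ and $H_{\rm eff}$. Below dissociation these are the rotational and vibrational levels, counted with multiplicity.

**Theorem 3.3.** *Assume G with $p=1$, and $E<\inf_{\mathcal U}\lambda_{q+1}$. Then*
$$|\mu_k(H)-\mu_k(H_{\rm eff})|\le Ce^{-\gamma/\epsilon},$$
*uniformly over all $k$ for which one of the two numbers is less than $E$.*

For scattering we take $M=2$. A *channel* consists of a division of the electrons between the nuclei that leaves at least one atom neutral, and a normalized internal eigenfunction of each atom. We require each atomic eigenvalue to converge, as $\epsilon\to0$, to a discrete eigenvalue of the infinite mass atom in a fixed permutation symmetry sector. A bare nucleus has eigenvalue zero.

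Let $z$ be the positions of the electrons relative to their own nuclei. Write $\varphi(z)$ for the product of the two eigenfunctions, $e_\epsilon$ for the sum of their eigenvalues, and $e=\lim e_\epsilon$. In the scaling used for $X$, the separation of the atomic centers of mass is $R=X+\epsilon^2\ell(z)$, where $\ell$ is linear with bounded coefficients. The free motion in $R$ is generated by
$$H_0=e_\epsilon-\frac{\epsilon^2}{2m_\epsilon}\Delta_R,\qquad m_\epsilon=1+O(\epsilon^2).$$
Set $\iota f=\Sigma[f(R)\varphi(z)]$. For two given channels, $\Omega^{\rm in}f$ and $\Omega^{\rm out}f$ are the respective limits of $e^{itH/\epsilon}\iota e^{-itH_0/\epsilon}f$ as $t\to-\infty$ and $t\to+\infty$.

We call $f=\int e^{i\xi\cdot R/\epsilon}\hat f(\xi)\,d\xi$ a *scattering profile* if $\hat f$ is supported in a fixed compact subset of $\{0<|\xi|^2/2<E-e\}$, and $\hat f$ and each of its derivatives are bounded by powers of $1/\epsilon$.

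**Theorem 3.4.** *Assume G and $M=2$. Consider two channels with limiting energies $e_{\rm in},e_{\rm out}<E$. Suppose that, as $|X|\to\infty$, the distance from $\{\lambda_p(X),\dots,\lambda_q(X)\}$ to $e_{\rm in}$ tends to zero, while the distance to $e_{\rm out}$ stays bounded away from zero. Then scattering profiles $f,f'$ in these channels satisfy*
$$|\langle\Omega^{\rm out}f',\,\Omega^{\rm in}f\rangle|\le Ce^{-\gamma/\epsilon}.$$

**Remark.** Suppose $N\le2$, $\sum Z_j\ge N$, and $\mathfrak h$ consists of the symmetric functions. Then $\lambda_1$ is isolated by Zhislin's theorem [Z], and simple by positivity. So G holds with $p=q=1$ whenever $\mathcal U$ is bounded, as for $\mathrm H_2$ below dissociation.

For $\mathrm{HeH}^+$, G holds for every $E_*$. Indeed, the low levels converge at infinity to those of the separated atoms [MoS]. The lowest of these, the helium ground state, is simple: its energy is at most $-11/4$, while the other divisions of the electrons give at least $-5/2$. Theorem 3.4 thus applies unconditionally to excitation and electron capture when a proton hits ground state helium, at any fixed energy.

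The last theorem does not use G. Let $a(t)$, $0\le t\le t_0$, be a collision free solution of $\dot a=\eta$, $\dot\eta=-\nabla\lambda_p(a)$, with action $S(t)$. Let $\phi_j(t)=\phi_j(A(t),B(t),\epsilon,a(t),\eta(t),\cdot)$ be the orthonormal basis of wave packets of [H2, HJ2] along this orbit. Each $e^{iS/\epsilon}\phi_j$ solves the Schrödinger equation whose potential is the second order Taylor polynomial of $\lambda_p$ at $a(t)$. The differential operator $W^{[l]}$ below is defined in Section 4.

**Theorem 3.5.** *Suppose $\lambda_p(a(t))$ is a simple isolated eigenvalue for $0\le t\le t_0$. Let $\Phi(X)$ be a real normalized eigenvector, continued along the orbit. Fix a normalized vector $(c_j(0))$ with finitely many non-zero entries. There are $g,g'>0$, a cutoff $\chi_0$ equal to one near the origin, and coefficients $c(t)=c(0)+O(\epsilon^{1/2})$, such that, with $l=\lfloor g/\epsilon\rfloor$,*
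$$\psi(t)=W^{[l]}\Big(\chi_0(X-a(t))\,\Phi(X)\,e^{iS(t)/\epsilon}\sum_{|j|\le g'/\epsilon}c_j(t)\,\phi_j(t)\Big)$$
*satisfies $\|\psi(0)\|=1+O(\epsilon)$ and*
$$\|e^{-itH/\epsilon}\psi(0)-\psi(t)\|\le Ce^{-\gamma/\epsilon},\qquad 0\le t\le t_0.$$
*The $c_j(t)$ solve an explicit finite linear system of ordinary differential equations.*

**Remark.** In analytic matrix models, transitions of size $e^{-c/\epsilon}$ do occur [HJ4]. We do not prove lower bounds for Coulomb systems or determine the best $\gamma$.

Sections 4–7 contain the common estimates. Theorems 3.1–3.3 follow in Section 8, Theorem 3.4 in Section 9, and Theorem 3.5 in Section 10.

## 4. An Expansion in the Nuclear Kinetic Energy

We use the frames centered at points of $\mathcal U$. For Theorem 3.5 we use instead those centered on the orbit, with $q=p$.

For a center $X^0$, let $\mathcal C$ be the contour at distance $\delta_0/2$ from $[\lambda_p(X^0),\lambda_q(X^0)]$. Take $r\le1$ small. By Lemma 2.1, (2.1) and a Neumann series,
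$$R_z(X)=(z-h(X))^{-1}:\mathfrak h\to\mathfrak h^2$$
is holomorphic and uniformly bounded for $z$ near $\mathcal C$ and complex $|X-X^0|<5r$. For real $X$ the contour encloses exactly $\lambda_p,\dots,\lambda_q$. This defines $P$ on the whole ball.

Define formal power series in $\epsilon^2$ by
$$\Pi=\sum_{n\ge0}\epsilon^{2n}\Pi_n,\qquad\Pi_n=\frac1{2\pi i}\oint_{\mathcal C}R_z(TR_z)^n\,dz,$$
$$W=\Pi P\,(P\Pi P)^{-1/2},\qquad\widehat H=W^*HW.\tag{4.1}$$
The inverse square root is the binomial series in $P\Pi P-P$, and the star is the formal adjoint. For a series $A=\sum\epsilon^{2n}A_n$ we write $A^{[l]}=\sum_{n\le l}\epsilon^{2n}A_n$.

In a frame, the coefficients of these series are differential operators in $X$. Their own coefficients are holomorphic with values in $\mathcal L(\mathfrak h,\mathfrak h^2)$, because each resolvent restores the two electronic derivatives that $T$ uses.

Call a function *regular* if it is a smooth $\mathfrak h$-valued function of $X$ in every frame. On regular functions these operators do not depend on the frame. Indeed, $R_z$ acts pointwise, $T$ acts in the sense of distributions, and the contours can be deformed into one another.

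**Lemma 4.1.** *We have $\Pi^*=\Pi$, $W^*W=P$, and*
$$\Pi^2=\Pi,\quad H\Pi=\Pi H,\quad WW^*=\Pi,\quad W^*\Pi=W^*,\quad\widehat HW^*=W^*H,\quad W\widehat H=HW.\tag{4.2}$$
*Moreover, $\widehat H=PHP+K$, where $K=\sum_{n\ge2}\epsilon^{2n}K_n$ and $K_n=PK_nP=K_n^*$.*

**Proof:** The series $\sum\epsilon^{2n}R_z(TR_z)^n$ is a two-sided formal inverse of $z-H$. It therefore commutes with $H$ and obeys the resolvent identity. Integration over two nested contours gives $\Pi^2=\Pi$. Symmetry follows from $R_z^*=R_{\bar z}$.

The definition gives $W^*W=P$ and $\Pi W=W=WP$. Hence $\Pi-WW^*$ is an idempotent series with no constant term, so it vanishes. The other identities in (4.2) follow.

Finally, $\Pi^2=\Pi$ gives $P\Pi_1P=0$. Thus $PW_1=0$ and $\widehat H_1=PTP$. ∎

Formula (4.1) suggests that the $n$th coefficients have order $2n$. Operators of that order would gain nothing on functions with momenta of size $1/\epsilon$. The next lemma supplies the gain.

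**Lemma 4.2.** *The operators $\Pi_n$, $W_n$, $W_n^*$ and $K_n$ have order at most $n$.*

**Proof:** The second order part of $T$ in $X$ is scalar. A commutator with $T$ therefore raises the order by at most one.

Assume the claim for $\Pi_0,\dots,\Pi_{n-1}$. By (4.2),
$$[h,\Pi_n]=-[T,\Pi_{n-1}],\qquad\Pi_n-P\Pi_n-\Pi_nP=\sum_{0<k<n}\Pi_k\Pi_{n-k}.$$
Both right sides have order at most $n$. If $\Pi_n$ had higher order, each coefficient $b$ of top order would satisfy $[h,b]=0$ and $b=Pb+bP$. The first relation gives $[P,b]=0$. The second then gives $(1-2P)b=0$, so $b=0$.

The claims for $W$ and $W^*$ follow by multiplying series. For $n\ge2$, the identity $W^*W=P$ gives $\sum_{i+j=n-1}W_i^*W_j=0$. Hence
$$K_n=\sum_{i+j=n}W_i^*hW_j+\sum_{i+j=n-1}W_i^*[T,W_j],$$
which has order at most $n$. ∎

## 5. Estimates of the Coefficients and of the States

In Sections 5 and 6, $A$ denotes any of $\Pi$, $W$, $W^*$, $K$.

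**Lemma 5.1.** *In each frame, $A_n=\sum_{|\alpha|\le n}a_{n\alpha}(X)\partial^\alpha$, and*
$$\|a_{n\alpha}(X)\|_{\mathfrak h\to\mathfrak h^2}\le C^{n+1}\,n^{2n-|\alpha|}$$
*on the complex ball of radius $4r$. Here $0^0=1$, and $C$ does not depend on the frame.*

**Proof:** Call $b_0Tb_1\cdots Tb_n$ a chain of length $n$ if the $b_i:\mathfrak h\to\mathfrak h^2$ are holomorphic with norm at most one on the ball of radius $5r$. By (4.1), $\Pi_n$ is an integral of such chains with total weight at most $C^{n+1}$. A product of chains is a chain, and the binomial series has positive radius of convergence. So the same description holds for $W_n$, $W_n^*$ and $K_n$.

Write a chain of length $n\ge1$ as $\sum a_\alpha\partial^\alpha$. We obtain $\sum a_\alpha\zeta^\alpha$ by replacing $\partial$ with $\partial+\zeta$ and applying the result to constant vectors. Let all $|\zeta_a|\le n$, and shrink the ball by $r/n$ at each factor $T$. By Cauchy's estimate each step costs at most $Cn^2$. Thus
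$$\Big\|\sum a_\alpha\zeta^\alpha\Big\|\le(Cn^2)^n$$
on the ball of radius $4r$. Cauchy's estimate in $\zeta$ gives $\|a_\alpha\|\le C^nn^{2n-|\alpha|}$. By Lemma 4.2, the terms with $|\alpha|>n$ cancel in $A_n$. ∎

We also need bounds on the functions to which these operators are applied. Choose a maximal $r/2$-separated set of centers $X^\nu\in\mathcal U$. Represent a function $u$ by the family $\big((U_\nu u)(X^\nu+Y)\big)_\nu$, and let derivatives act in $Y$.

Write $\|u\|_{\rho,s}$ for the norm in $L^2(\{|Y|<\rho\};\ell^2(\mathfrak h^s))$, omitting $s$ when it is zero. Bounded overlap gives
$$\|\mathbf 1_{\mathcal U}u\|\le\|u\|_\rho\le C\|u\|,\qquad r\le\rho\le3r.$$
Put
$$N_\rho(u)=\sum_{|\beta|\le2}\|(\epsilon\partial)^\beta u\|_{\rho,\,2-|\beta|}.$$
For a linear map $S$ from a Hilbert space to functions, the same symbols denote operator norms. Everything in Sections 5 and 6 also holds for any subfamily of the frames.

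**Lemma 5.2.** *Let $L=H$ or $L=H-\epsilon^2[T,P]$. Let $r\le\rho\le3r$ and $k_0\le r/(2\epsilon)$. Suppose the values of $S$ lie, locally in $Y$, in the second Sobolev space, and*
$$LS=SB+D.$$
*Assume that $\|B\|\le C$, that $D$ has smooth values, and that $\|(\epsilon\partial)^\alpha D\|_\rho\le\tau\Lambda_0^{|\alpha|}$ for $|\alpha|\le k_0$. Then the values of $S$ are smooth $\mathfrak h^2$-valued functions of $Y$, and*
$$N_{\rho-(|\alpha|+1)\epsilon}\big((\epsilon\partial)^\alpha S\big)\le\Lambda^{|\alpha|+1}\big(\|S\|_\rho+\tau\big),\qquad|\alpha|\le k_0.$$
*The constant $\Lambda$ does not depend on $\epsilon$, $\rho$ or $\tau$.*

**Proof:** Both operators have the form
$$-\tfrac{\epsilon^2}2\Delta+h+\epsilon\sum t_a\,\epsilon\partial_a+\epsilon^2t_0,$$
with coefficients as in Lemma 2.1 on the ball of radius $4r$. We first show
$$N_{\rho-\epsilon}(u)\le C(\|Lu\|_\rho+\|u\|_\rho).\tag{5.1}$$

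Let $L_0=-\frac{\epsilon^2}2\Delta+h|_{Y=0}$. For compactly supported $u$, the Fourier transform and (2.1) give $N_\rho(u)\le C(\|L_0u\|_\rho+\|u\|_\rho)$. Since $\|(L-L_0)u\|_\rho\le(Cr+O(\epsilon))N_\rho(u)$, the same holds for $L$ if $r$ is small.

For general $u$, take $\theta$ equal to one for $|Y|\le\rho-\epsilon$ and supported in $|Y|<\rho$, with $\epsilon\nabla\theta$ and $\epsilon^2\nabla^2\theta$ bounded. Interpolation and integration by parts give
$$\|\theta u\|_{\rho,1}^2+\|\epsilon\nabla(\theta u)\|_\rho^2\le CN_\rho(\theta^2u)\|u\|_\rho+C\|u\|_\rho^2.$$
So $\|[L,\theta^2]u\|_\rho^2$ has a bound of the same form. Applying the compactly supported estimate to $\theta^2u$ proves (5.1).

Smoothness follows from (5.1) by difference quotients. Let $s_k$ be the maximum over $|\alpha|=k$ of the quantity to be estimated. Apply (5.1) to $(\epsilon\partial)^\alpha S$ at radius $\rho-k\epsilon$. In Leibniz's rule, the terms with $j$ derivatives on the coefficients of $L$ contribute at most
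$$\binom kj\,j!\,\epsilon^jC^{j+1}s_{k-j}\le C^{j+1}s_{k-j},$$
since $k\epsilon\le1$. Thus $s_0\le C(\|S\|_\rho+\tau)$ and
$$s_k\le C\tau\Lambda_0^k+\sum_{j=1}^kC^{j+1}s_{k-j}.$$
The claim follows by induction if $\Lambda$ is large. ∎

## 6. Optimal Truncation

From now on $l=\lfloor g/\epsilon\rfloor$. We impose finitely many smallness conditions on $g>0$. For given $\rho$ and $s$, put
$$[S]_{\Lambda,k}=\max_{|\alpha|\le k}\Lambda^{-|\alpha|}\|(\epsilon\partial)^\alpha S\|_{\rho,s}.$$

**Definition.** A family $S$ of maps with regular values is *tame* in $\mathfrak h^s$ at radius $\rho$ if there are $\Lambda$ and $\kappa\in(0,1]$, independent of $g$, such that $[S]_{\Lambda,\kappa/\epsilon}=O(1)$ for every small $g$. It is *negligible* if this quantity is $O(e^{-\gamma/\epsilon})$, where $\gamma$ may depend on $g$.

A *cutoff* is a smooth function $0\le\chi\le1$ with
$$|(\epsilon\partial)^\alpha\chi|\le C^{|\alpha|}\qquad\text{for }|\alpha|\le1/\epsilon.$$
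Two sets at a fixed positive distance can be separated by a cutoff. It suffices to convolve a characteristic function with $\lceil1/\epsilon\rceil$ mollifiers of width $c\epsilon$.

**Lemma 6.1.** *Let $S$ be tame in $\mathfrak h^2$ at a radius $\rho\le2r$.*

*(a) The maps $A^{[l]}S$ and $\chi S$ are tame in $\mathfrak h^2$, and $HS$ is tame in $\mathfrak h$. They are negligible if $S$ is. For $A^{[l]}S$, the hypothesis on $S$ is needed only in $\mathfrak h$.*

*(b) For fixed $k\ge1$, $\|(A^{[l]}-A^{[k-1]})S\|_\rho=O(\epsilon^k)$.*

*(c) Truncate each series in an identity of (4.2) at order $l$, and apply both sides to $S$. The difference is negligible in $\mathfrak h$. It is negligible in $\mathfrak h^2$ if $H$ does not occur.*

*(d) There is $\Lambda_1$, independent of $g$, with $\|(PH)^kS\|_\rho\le C\Lambda_1^k$ for $2k\le\kappa/\epsilon$.*

*(e) If $\rho=2r$ and $\|S\|_{2r}=O(e^{-\gamma/\epsilon})$, then $S$ is negligible in $\mathfrak h$ at radius $r$.*

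**Proof:** We may take $\Lambda$ large. Let $k\le1/\epsilon$, and let $b$ be bounded and holomorphic at radius $3r$. The Leibniz estimate in the last proof gives
$$[bS]_{\Lambda,k}\le C\sup\|b\|\,[S]_{\Lambda,k}.$$
For $|\alpha|\le n\le k$ we have $(\epsilon n)^{2n-|\alpha|}\le(\epsilon n)^n$. Lemma 5.1 therefore gives
$$[\epsilon^{2n}A_nS]_{\Lambda,k-n}\le C\,(C\Lambda\epsilon n)^n\,[S]_{\Lambda,k},\tag{6.1}$$
with $\mathfrak h^2$ on the left and $\mathfrak h$ on the right.

Likewise, $h$ and $\epsilon^2T$ cost two derivatives and a factor $C\Lambda^2$, from $\mathfrak h^2$ to $\mathfrak h$. A cutoff replaces $\Lambda$ by $\Lambda+C$.

Choose $g\le\kappa/4$ with $C\Lambda g\le1/2$. Summing (6.1) over $n\le l$ proves (a) and (b).

In (c), all terms of total degree at most $l$ cancel. There remain $O(l^2)$ terms, each of size $O(2^{-l})$ by (6.1).

Part (d) follows by iteration, because $P$ maps $\mathfrak h$ to $\mathfrak h^2$.

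For (e), multiply $S$ by a cutoff that equals one at radius $r$ and is supported at radius $2r$. Let $\Lambda$ be a tameness constant for the product. Apply Plancherel's theorem and
$$|\xi|^{|\alpha|}\le\Lambda_2^{|\alpha|}\big(1+|\xi/\Lambda_2|^k\big),\qquad |\alpha|\le k=\lfloor\kappa/\epsilon\rfloor,\quad \Lambda_2=2\sqrt d\,\Lambda.\qquad∎$$

**Remark.** The proofs of (a)–(c) use only pointwise inequalities. They hold on subsets of the ball, and in supremum norms. Apart from the statement about cutoffs, they also hold on complex balls. They remain valid if $\epsilon\partial$ is replaced in the operators by $\epsilon\partial+i\xi$, with $\xi$ bounded.

## 7. Localization in the Classically Allowed Region

Set $E_j=E+j(E_*-E)/4$ for $j=1,2,3$, and let $F=F_{E_1}$. Lemma 5.2, with $B=HF$ and $D=0$, shows that $F$ is tame in $\mathfrak h^2$ at radius $2r$.

Call a frame *inner* if $\lambda_p<E_3$ on its ball of radius $r$, and *outer* otherwise. We take $r$ so small that $\lambda_p\ge E_2$ on the outer balls of radius $2r$.

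A state in $\operatorname{Ran}F$ need not be small on these balls, since lower electronic levels may be accessible there. We show that its component along $\Pi^{[l]}$ is small. Two elementary lemmas are needed.

**Lemma 7.1.** *Let $B_1\ge b_1$ and $B_2\le b_2<b_1$ be self-adjoint, with $B_2$ bounded. If a bounded $S$ maps into the domain of $B_1$, then*
$$\|S\|\le\|B_1S-SB_2\|/(b_1-b_2).$$

**Proof:** We have $S=\int_0^\infty e^{-tB_1}(B_1S-SB_2)e^{tB_2}\,dt$. ∎

**Lemma 7.2.** *Let $0\le m(\rho)\le C$ on $[r,2r]$, and fix $j\ge1$. Suppose that, for $r\le\rho\le3r/2$,*
$$m(\rho)\le\tfrac1{12}\,m(\rho+j\epsilon)+\sum_{n=1}^l(C\epsilon n)^n\,m(\rho+(n+j)\epsilon)+\tau.\tag{7.1}$$
*If $g$ is small, then $m(5r/4)\le2\tau+Ce^{-r/(4j\epsilon)}$.*

**Proof:** Let $m_*$ be the supremum of $e^{-(\rho-5r/4)/(j\epsilon)}m(\rho)$ on $[5r/4,2r]$. For $\rho\ge3r/2$ this function is at most $Ce^{-r/(4j\epsilon)}$. For smaller $\rho$ it is at most
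$$\Big(\frac e{12}+\sum_{n=1}^l(C\epsilon n)^ne^{n+1}\Big)m_*+\tau\le\frac{m_*}2+\tau,$$
because the sum is $O(\epsilon)$. ∎

**Lemma 7.3.** *In the outer frames, $\Pi^{[l]}F$ and $W^{*[l]}F$ are negligible in $\mathfrak h^2$ at radius $r$.*

**Proof:** All norms refer to the outer frames. Put $S=\Pi^{[l]}F$ and $m(\rho)=\|S\|_\rho$. By Lemma 6.1(c), both $D=HS-SH$ and $\Pi^{[l]}S-S$ are negligible at radius $2r$. Lemma 5.2 gives, with $\tau=Ce^{-\gamma/\epsilon}$,
$$N_\rho\big((\epsilon\partial)^\alpha S\big)\le\Lambda^{|\alpha|+1}\big(m(\rho+(|\alpha|+1)\epsilon)+\tau\big).\tag{7.2}$$
This holds for $|\alpha|\le\kappa/\epsilon$, as long as the radii stay in $[r,2r]$.

Up to a negligible term, $(1-P)S$ equals $\sum_{n=1}^l\epsilon^{2n}\Pi_nS$. Lemma 5.1 and (7.2) therefore give
$$\|(1-P)S\|_\rho\le\sum_{n=1}^l(C\epsilon n)^n\,m(\rho+(n+1)\epsilon)+C\tau.\tag{7.3}$$

Choose a constant $b$ with $h+b(1-P)\ge E_2$ on the outer balls of radius $2r$. Let $B_1$ be the direct sum of the Dirichlet realizations of $H+b(1-P)$ on these balls. Then $B_1\ge E_2$.

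Take $\theta$ equal to one at radius $\rho$ and supported at radius $\rho+(j-1)\epsilon$, with $|\epsilon\nabla\theta|+|\epsilon^2\Delta\theta|\le C/j$. We have
$$B_1\theta S-\theta SH=[H,\theta]S+b\,\theta(1-P)S+\theta D.$$
By (7.2) with $\alpha=0$, the commutator term has norm at most $(C/j)(m(\rho+j\epsilon)+\tau)$.

Since $H\le E_1$ on $\operatorname{Ran}F$, Lemma 7.1 and (7.3) yield (7.1), with $C\tau$ in place of $\tau$, for a large fixed $j$. So $m(5r/4)$ is exponentially small. By (7.2), $S$ is negligible at radius $r$.

The second claim follows from $W^*\Pi=W^*$ and Lemma 6.1. ∎

## 8. Exponentially Long Times and Energy Levels

We write $S\approx S'$ for $\|S-S'\|\le Ce^{-\gamma/\epsilon}$.

Choose a cutoff $\chi$ that equals one on $\{\lambda_p<E_3\}$ and is supported in $\mathcal U$, at distance more than $5r$ from its complement. This is possible for small $r$, by the Lipschitz bound on $\lambda_p$. Define
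$$V=\chi W^{*[l]}F,\qquad J=\chi\Pi^{[l]}F,\qquad K_\chi=\chi K^{[l]}\chi.$$

Values of $\mathfrak h^2$-tame maps supported in $\operatorname{supp}\chi$ lie in the domain of $H$. If they also lie in $\operatorname{Ran}\mathbf P$, cutting off at infinity shows that they lie in the domain of $H_{\rm BO}$, which acts on them as $PH$. We may also integrate by parts between such a function and any tame function. To see this, insert a partition of unity subordinate to the frames; tameness makes the sums converge absolutely.

We claim that
$$(H_{\rm BO}+K_\chi)V\approx VH,\quad HJ\approx JH,\quad W^{[l]}\chi V\approx J,\quad\chi W^{*[l]}J\approx V.\tag{8.1}$$
On the inner balls $\chi=1$, and these relations follow from Lemma 6.1(c). On the outer balls every term is negligible by Lemma 7.3.

Lemmas 6.1(b) and 7.3 also show that $PF=O(\epsilon)$ on the outer balls. Using Lemma 6.1(b) on the inner balls, we obtain
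$$\|V-\mathbf PF\|+\|J-\mathbf PF\|\le C\epsilon.\tag{8.2}$$

The operator $K_\chi$ has high order, so we restrict it to bounded energies. Let $\Lambda_1$ be as in Lemma 6.1(d), for both $V$ and $K_\chi V$. Put
$$\widehat F=\mathbf 1_{(-\infty,\,2\Lambda_1]}(H_{\rm BO}).$$
This projection does not depend on $g$. The spectral theorem and Lemma 6.1(d) give
$$(1-\widehat F)V\approx0,\qquad(1-\widehat F)K_\chi V\approx0.\tag{8.3}$$

In a frame, and in a smooth orthonormal basis of $\operatorname{Ran}P$, the operator $H_{\rm BO}$ is a finite elliptic system with smooth coefficients. Functions in its domain are therefore locally in the second Sobolev space inside $\mathcal U$. On them it acts as $H-\epsilon^2[T,P]$.

Apply Lemma 5.2 in the frames whose balls of radius $2r$ meet $\operatorname{supp}\chi$. It shows that $\chi\widehat F$ is tame at radius $2r$. After a further decrease of $g$, we can define
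$$H_{\rm eff}=H_{\rm BO}+\widehat FK_\chi\widehat F,\qquad\mathbf W=W^{[l]}\chi\widehat F,\qquad\mathbf\Pi=\mathbf 1_{(1/2,\infty)}(\mathbf W\mathbf W^*).\tag{8.4}$$

**Proof of Theorems 3.1 and 3.2:** By Lemma 6.1, $\mathbf W$ is uniformly bounded and $\|K_\chi\widehat F\|\le C\epsilon^2$. Since $K_\chi$ is symmetric, $H_{\rm eff}$ is self-adjoint.

By (8.3) and Lemma 6.1(e), $\chi(1-\widehat F)V$ is negligible. Hence $K_\chi\widehat FV\approx K_\chi V$ and $\mathbf WV\approx W^{[l]}\chi V$. Also, $\mathbf W^*$ acts on tame functions as $\widehat F\chi W^{*[l]}$. With (8.1) and (8.3), these facts give
$$H_{\rm eff}V\approx VH,\qquad\mathbf WV\approx J,\qquad\mathbf W^*F\approx V\approx\mathbf W^*J.\tag{8.5}$$

It follows that $\mathbf W\mathbf W^*F\approx J\approx(\mathbf W\mathbf W^*)^2F$. For real $s$,
$$|\mathbf 1_{(1/2,\infty)}(s)-s|\le2|s^2-s|.$$
The functional calculus therefore gives
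$$\mathbf\Pi F\approx J.\tag{8.6}$$

Duhamel's formula, (8.1) and (8.5) imply
$$\|e^{-itH/\epsilon}J-Je^{-itH/\epsilon}\|+\|e^{-itH_{\rm eff}/\epsilon}V-Ve^{-itH/\epsilon}\|\le C|t|e^{-\gamma/\epsilon}.$$
Thus, up to errors $C(1+|t|)e^{-\gamma/\epsilon}$, the following operators coincide:
$$e^{-itH/\epsilon}\mathbf\Pi F,\qquad\mathbf\Pi e^{-itH/\epsilon}F,\qquad\mathbf WVe^{-itH/\epsilon},\qquad\mathbf We^{-itH_{\rm eff}/\epsilon}\mathbf W^*F.$$
The bounds of order $\epsilon$ follow from (8.2), (8.5) and (8.6). ∎

**Proof of Theorem 3.3:** Put $e_1=\min\{E_*,\inf_{\mathcal U}\lambda_{q+1}\}>E$. Then $H\ge-C\mathbf P+e_1(1-\mathbf P)$. So $\|\mathbf P\psi\|\ge c\|\psi\|$ on $\operatorname{Ran}F_E$. By (8.2), $\|V\psi\|\ge c\|\psi\|$ there.

Suppose $\mu_k(H)<s\le E$. By (8.5) and Lemma 7.1,
$$\|\mathbf 1_{(s+\tau,\infty)}(H_{\rm eff})\,VF_s\|\le C\tau^{-1}e^{-\gamma/\epsilon}.$$
This is less than $c$ when $\tau$ is a large multiple of $e^{-\gamma/\epsilon}$. Then $\mathbf 1_{(-\infty,s+\tau]}(H_{\rm eff})V$ is injective on $\operatorname{Ran}F_s$, which has dimension at least $k$. Letting $s$ decrease to $\mu_k(H)$, we obtain $\mu_k(H_{\rm eff})\le\mu_k(H)+\tau$.

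Conversely, let $u$ lie in the spectral subspace of $H_{\rm eff}$ for $(-\infty,E]$. In the sense of forms,
$$\langle u,Hu\rangle=\langle u,H_{\rm BO}u\rangle\le(E+C\epsilon^2)\|u\|^2.$$
Since $E<E_1$ and $H\ge-C$, we have $\|Fu\|\ge c\|u\|$. By (8.2), $\|V^*u\|\ge c\|u\|$.

The preceding argument, applied to $V^*$, gives $\mu_k(H)\le\mu_k(H_{\rm eff})+\tau$ whenever $\mu_k(H_{\rm eff})<E$. ∎

## 9. Scattering Theory

The wave operators converge at a polynomial rate in time. At the times allowed by Theorem 3.2, they have therefore converged up to exponentially small errors. What remains is to identify $\mathbf\Pi$ on widely separated atoms.

Fix either channel. Put $e(\xi)=e_\epsilon+|\xi|^2/(2m_\epsilon)$ and $f_t=e^{-itH_0/\epsilon}f$. Then
$$\iota f_t=\int e^{i(\xi\cdot X-te(\xi))/\epsilon}\,\hat f(\xi)\,u_\xi(X)\,d\xi,\qquad u_\xi=\Sigma\big[e^{i\epsilon\xi\cdot\ell(z)}\varphi(z)\big].\tag{9.1}$$
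A subscript $\xi$ on an operator denotes conjugation, as in $H_\xi=e^{-i\xi\cdot X/\epsilon}He^{i\xi\cdot X/\epsilon}$. If $I$ is the Coulomb interaction between the two atoms, then
$$(H_\xi-e(\xi))u_\xi=\Sigma\big[Ie^{i\epsilon\xi\cdot\ell(z)}\varphi\big].$$
Below, $\xi$ is bounded, and $r$ is small in a way that depends on the two channels.

**Lemma 9.1.** *In frames with $|X^0|$ large, $u_\xi$ and its first two $\xi$-derivatives are holomorphic and uniformly bounded in $\mathfrak h^2$ on the complex ball of radius $4r$. On that ball,*
$$\|(H_\xi-e(\xi))u_\xi\|\le C|X^0|^{-2}.$$

**Proof:** The proof of Lemma 2.1 applies to each atomic Hamiltonian. Its finite mass correction is $O(\epsilon^2)$ from the second Sobolev space to $L^2$.

Let $P_{\rm at}$ be its Riesz projection, in the given sector, for a small circle around the limiting eigenvalue. By a Neumann series, $P_{\rm at}$ is holomorphic in the frame and bounded into the second Sobolev space. The same holds with the weight $(1+\sigma^2\sum_i|x_i-X_j^0|^2)^2$ for a small fixed $\sigma$. Indeed, conjugation by this weight changes the Hamiltonian by $O(\sigma)$ in the same operator norm.

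The atomic eigenfunction can be written as $P_{\rm at}v$, with $v$ bounded in a fixed finite dimensional space of Gaussians times polynomials in $z$. In the frame, $v$ is holomorphic and has Gaussian decay. So $\varphi$ is holomorphic and bounded in the weighted second Sobolev space. The imaginary part of $z$ is bounded in the frame, and the first claim follows.

Where $|z|\le c|X^0|$, Taylor's formula and neutrality give $|I|\le C(1+|z|)|X^0|^{-2}$. Elsewhere we have $1\le C|z|^2|X^0|^{-2}$, and we use Hardy's inequality and the weighted bound. ∎

For the incoming channel, set $Q=1-\Pi^{[l]}$, $Q^0=1-P$ and $\mathbf Q=1-\mathbf\Pi$. For the outgoing channel, set $Q=\Pi^{[l]}$, $Q^0=P$ and $\mathbf Q=\mathbf\Pi$. Since $e_{\rm in}<E$, we have $\lambda_p<E$ and $\chi=1$ for large $|X|$.

**Lemma 9.2.** *For large $|X|$, $\ \|Q_\xi u_\xi(X)\|\le C(|X|^{-2}+e^{-\gamma/\epsilon})$.*

**Proof:** Work in the frame centered at $X$. Put $v=Q_\xi u_\xi$ and $\tau=C(|X|^{-2}+e^{-\gamma/\epsilon})$. Lemma 9.1 and the remark after Lemma 6.1 give, on the complex ball of radius $2r$,
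$$(H_\xi-e(\xi))v=O(\tau),\qquad(1-Q^0)v=(Q_\xi-Q^0)v+O(\tau).\tag{9.2}$$

At the center, $h-e$ is boundedly invertible on $\operatorname{Ran}Q^0$, by G and the hypothesis on the channel. By (2.1), and by perturbation for small $r$,
$$\|v\|_{\mathfrak h^2}\le C\|(h-e)v\|+C\|(1-Q^0)v\|\tag{9.3}$$
at every point of the complex ball.

Let $m(\rho)$ be the supremum of $\|v\|_{\mathfrak h^2}$ on the complex ball of radius $\rho$. The difference between $H_\xi-e(\xi)$ and $h-e$ consists of terms containing $\epsilon\partial$ and a term that is $o(1)$ from $\mathfrak h^2$ to $\mathfrak h$. By (9.2) and Cauchy's estimate, the first term on the right of (9.3) is at most
$$(C/j+o(1))\,m(\rho+j\epsilon)+C\tau.$$
By (9.2), Lemma 5.1 and Cauchy's estimate, the second is at most
$$\sum_{n=1}^l(C\epsilon n)^n\,m(\rho+n\epsilon)+C\tau.$$
Lemma 7.2, with $j$ large, completes the proof. ∎

**Proof of Theorem 3.4:** For fixed $z$, the interaction $I$ is a sum of Coulomb potentials in $R$. Their total charge is zero, and their centers lie within $C|z|$ of the origin. Hence $\int|I|^2dR\le C|z|$.

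The free dispersive estimate gives $\|f_t\|_\infty\le\epsilon^{-C}|t|^{-3/2}$, so $\|If_t\varphi\|\le\epsilon^{-C}|t|^{-3/2}$. By Cook's argument the limit $\Omega f$ exists in each channel, and
$$\|e^{-itH/\epsilon}\Omega f-\iota f_t\|\le\epsilon^{-C}|t|^{-1/2}.\tag{9.4}$$
Here $t<0$ for the incoming channel and $t>0$ for the outgoing one. By the intertwining property, $\Omega f\in\operatorname{Ran}F_E$.

Fix one $\gamma$ for which Theorem 3.2, (8.6) and Lemma 9.2 hold. Let $|t|=t_1=e^{\gamma/(2\epsilon)}$. Choose a shell $ct_1<|X|<Ct_1$ outside which
$$|X-t\xi/m_\epsilon|\ge c(|X|+t_1)\qquad\text{for }\xi\in\operatorname{supp}\hat f.$$
Let $\theta$ be a cutoff equal to one on the shell and supported within distance one of it.

Two integrations by parts in (9.1) bound $\iota f_t$ outside the shell by $\epsilon^{-C}(|X|+t_1)^{-2}$. Therefore
$$\|(1-\theta)\iota f_t\|\le\epsilon^{-C}t_1^{-1/2}.$$

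The function $Q\theta\iota f_t$ is given by (9.1) with amplitude $Q_\xi\theta u_\xi$. Inside the shell this amplitude is $O(t_1^{-2})$, by Lemma 9.2. Outside, the amplitude and its first two $\xi$-derivatives are bounded, by Lemma 9.1 and (6.1), so we can again integrate by parts twice. The support has volume $O(t_1^3)$. Thus
$$\|Q\theta\iota f_t\|\le\epsilon^{-C}t_1^{-1/2}.$$
Taking the adjoint of (8.6) and using (9.4), we conclude that
$$\|F\,\mathbf Q\,e^{-itH/\epsilon}\Omega f\|\le\epsilon^{-C}t_1^{-1/2}.\tag{9.5}$$

Let $\psi(t)$ and $\psi'(t)$ be the evolutions of $\Omega^{\rm in}f$ and $\Omega^{\rm out}f'$. Up to errors $\epsilon^{-C}t_1^{-1/2}$,
$$\langle\psi'(0),\psi(0)\rangle=\langle\psi'(-t_1),\mathbf\Pi\,\psi(-t_1)\rangle=\langle\psi'(t_1),\mathbf\Pi\,\psi(t_1)\rangle=0.$$
The first and last steps use (9.5) in the two channels, and the middle step uses Theorem 3.2. ∎

## 10. Coherent States

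**Proof of Theorem 3.5:** At time $t$ we use the single frame centered at $a(t)$, and put $y=X-a(t)$. All constants are uniform in $t$. In this frame
$$\Phi=P\Phi_0/\langle\Phi_0,P\Phi_0\rangle^{1/2},\qquad\Phi_0=\Phi(a(t)),$$
so $\Phi$ is holomorphic.

The scalar operator $f\mapsto\langle\Phi,T(\Phi f)\rangle_{\mathfrak h}$ is real and symmetric, with principal part $-\Delta/2$. It therefore has no first order term. By Lemma 5.1,
$$\widehat H^{[l]}(\Phi f)=\Phi\Big(-\frac{\epsilon^2}2\Delta+\lambda_p+\epsilon^2\sum_{|\alpha|\le l}b_\alpha\,(\epsilon\partial)^\alpha\Big)f.\tag{10.1}$$
For any fixed $\Lambda$ and small $g$, we have $\sum_\alpha\Lambda^{|\alpha|}\sup|b_\alpha|\le C$ on the complex ball of radius $3r$.

Let $l'=\lfloor g'/\epsilon\rfloor$. We choose $g'$ small, and then $g\le g'/4$. Let $\mathcal B_1$ be the sum of the Taylor terms of $\lambda_p$ of degrees $3,\dots,l'$. Let $\mathcal B_2$ be the sum in (10.1), with each $b_\alpha$ replaced by its Taylor polynomial of degree $l'$.

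By [H2], the components of $y$ and $-i\epsilon\nabla-\eta$ are $\epsilon^{1/2}$ times linear combinations of raising and lowering operators, with bounded coefficients. Hence each $\mathcal B_i$ has the form
$$\sum_{|w|\le2l'}k_w\,\epsilon^{|w|/2}\,w,\qquad\sum_w|k_w|\,\varrho^{|w|}\le C.$$
Here $w$ runs over products of $|w|$ ladder operators, and $\varrho>0$ is fixed. In $\mathcal B_1$, only lengths $|w|\ge3$ occur.

Such a product shifts the index $j$ by a fixed amount, to $j'$ say. It multiplies by a factor of at most $(n+|w|)^{|w|/2}$, where $n=\min\{|j|,|j'|\}$. Let $\mathcal N\phi_j=|j|\phi_j$, and let $P_{l'}$ project onto $|j|\le l'$. For $v\in\operatorname{Ran}P_{l'}$ we obtain
$$\epsilon^{|w|/2}\|wv\|\le(3g')^{|w|/2}\|v\|,$$
$$\epsilon^{|w|/2}|\langle v,wv\rangle|\le\epsilon\,|w|\,(3g')^{|w|/2-1}\langle v,(\mathcal N+1)v\rangle\qquad(|w|\ge2).\tag{10.2}$$
We require $e\sqrt{3g'}\le\varrho/2$.

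Define $c(t)$, in the basis $\phi_j(t)$, by
$$i\epsilon\dot c=P_{l'}(\mathcal B_1+\epsilon^2\mathcal B_2)\,c.$$
Put $v=e^{\vartheta(t)\mathcal N}c$, with $0<\vartheta\le1$. Conjugation by $e^{\vartheta\mathcal N}$ multiplies $w$ by a factor that differs from one by at most $\vartheta|w|e^{|w|}$. Since $\mathcal B_1$ is symmetric, (10.2) gives
$$\frac d{dt}\|v\|^2\le(2\dot\vartheta+C\vartheta)\langle v,\mathcal Nv\rangle+C\|v\|^2.$$
With $\vartheta=e^{-Ct}$, the norm of $v$ stays bounded on $[0,t_0]$. Consequently $\|\dot c\|\le C\epsilon^{1/2}$, and
$$\|(1-P_{l'})\mathcal B_ic\|\le C\sum_w|k_w|(3g')^{|w|/2}e^{-\vartheta(l'-|w|)}\le Ce^{-\vartheta l'}.\tag{10.3}$$

The same ladder estimates show that every $f$ in the span of the $\phi_j$ with $|j|\le3l'$ satisfies
$$\big\||y|^k(\epsilon\partial)^\sigma f\big\|\le(Cg')^{k/2}\Lambda^{|\sigma|}\|f\|,\qquad k,\,|\sigma|\le l'.\tag{10.4}$$
In particular, $f=e^{iS/\epsilon}\sum c_j\phi_j$ is tame, and the vectors in (10.3) are negligible. If $g'$ is small, (10.4) with $k=l'$ shows that $f$ is negligible on $|y|\ge r/4$.

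It remains to estimate the Taylor remainders. Let $b$ be $\lambda_p$ or one of the $b_\alpha$. Its remainder after degree $l'$ is bounded by $3\sup|b|$ on the complex ball of radius $2r$. For $|\sigma|\le l'/2$ and $|y|\le r$, Cauchy's estimate and the Schwarz lemma bound $(\epsilon\partial)^\sigma$ of the remainder by
$$C^{|\sigma|+1}\sup|b|\;|y/r|^{\lfloor l'/2\rfloor}.$$
By (10.4), the remainders make a negligible contribution to (10.1) when $g'$ is small.

Take a cutoff $\chi_0$ equal to one for $|y|\le r/4$ and supported in $|y|<r/2$. Put $u=\chi_0\Phi f$. Then $u$ is tame, and the estimates above show that $(i\epsilon\partial_t-\widehat H^{[l]})u$ is negligible.

The operator $W^{[l]}$ depends neither on the frame nor on time. By $HW=W\widehat H$ and Lemma 6.1, the function $\psi=W^{[l]}u$ satisfies
$$\|(i\epsilon\partial_t-H)\psi\|\le Ce^{-\gamma/\epsilon},\qquad\|\psi-u\|\le C\epsilon.$$
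Duhamel's formula proves the theorem. ∎

The finite system for $c(t)$ follows [HJ1], and the ladder estimates follow [HJ2]. The decreasing weight $\vartheta(t)$ is the usual device of the Cauchy–Kovalevskaya method.
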